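# Energy quantization and bubble trees for sign-changing solutions of the planar Lane–Emden problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the limit energies, as $p\to\infty$, of arbitrary bounded-energy solutions of the planar Lane–Emden problem lie in a discrete set that does not depend on the domain. The quanta are indexed by finite trees, and we list all levels below $5\cdot8\pi e$. Conversely, every tree satisfying explicit nonresonance conditions is realized by solutions in every smooth bounded domain. This proves a conjecture of Battaglia, Ianni and Pistoia and disproves a conjecture of Wang, Wei, Wu and Zhao. The quantization theorem allows Hénon weights and determines the constant left open by Chen and Li.

## 1. Introduction

Let $\Omega\subset\mathbb R^2=\mathbb C$ be a smooth bounded domain. We study, as $p\to\infty$, solutions of
$$-\Delta u=W|u|^{p-1}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\tag{1.1}$$
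with bounded energy $\mathcal E(u)=p\int|\nabla u|^2=p\int W|u|^{p+1}$. The main case is $W\equiv1$. As in [CL], we also allow
$$W=h\prod_i|x-q_i|^{2\alpha_i},$$
with finitely many distinct $q_i\in\Omega$, $\alpha_i>0$, $C^{-1}\le h\le C$ and $|\nabla h|\le C$. The function $h$ may depend on $p$. The Green function is $G(x,x')=-\frac1{2\pi}\log|x-x'|-H(x,x')$, and $R(x)=H(x,x)$ is the Robin function.

### Known results

For positive solutions with $W\equiv1$, the limit energy lies in $8\pi e\,\mathbb N$ [DIP2, DGIP, Th]. For positive solutions with weights, Chen and Li [CL] showed that a concentration point $q_i$ carries the energy $8\pi e(1+\alpha_i)c^2$ for some $c\ge1$. They proved $c=1$ when $\alpha_i\notin\mathbb N$.

For sign-changing solutions with $W\equiv1$, the following is known.

* Concentration occurs at finitely many points [DIP1].
* Radial solutions are towers of bubbles, with known energies [GGP, IS]. Towers exist in certain symmetric domains [DIP1, PR].
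* Battaglia, Ianni and Pistoia [BIP] constructed, in domains with dihedral symmetry, clusters of four or five bubbles around one of the opposite sign. They conjectured that such clusters exist in every domain [BIP, Remark 1.6].
* Wang, Wei, Wu and Zhao [WWWZ] recently proved bubble tree convergence with no mass in the necks. They derived necessary relations among peak values, masses and distances, and applied them to two symmetric configurations. They conjectured that every singular Liouville bubble arising from the Dirichlet problem has exactly one singular point [WWWZ, Remark 1.7].

Singular Liouville bubbles have a continuum of possible masses, so a bubble decomposition does not by itself quantize the energy. To my knowledge, it was open whether the limit energies form a discrete set, and no tower or cluster had been constructed without symmetry.

### Balanced trees

Consider a finite rooted tree whose root $o$ has exactly one child, denoted $*$. Write $v^-$ for the parent of $v$. Sums $\sum_c$ run over the children of $v$.

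Give the vertices heights with $t_o=0$ and $t_v>t_{v^-}$, and extend $t$ linearly along edges. Let $U$ be continuous on the tree and affine on edges, with $U(o)=0$. Put $U_v=U(v)$, and let $m_v=dU/dt$ on the edge ending at $v$.

Fix $a\ge1$. The edges of one path starting with $o*$ have weight $a_v=a$, and all other edges have weight $a_v=1$. When $W\equiv1$, only $a=1$ occurs. Put $\mu_v=a_vm_v-\sum_ca_cm_c$.

**Definition.** These data form a *balanced tree $T$ of weight $a$* if $|U|\le e^{2t}$ everywhere and each vertex $v\ne o$ satisfies:

* **(T1)** $m_v\neq0$.
* **(T2)** Either $\mu_v=0$ and $v$ has at least two children (a *free* vertex), or $\mu_v\ne0$ and $U_v=\sigma_ve^{2t_v}$ with $\sigma_v=\operatorname{sgn}\mu_v$ (a *bubble* vertex).
* **(T3)** $a_vm_v^2-\sum_ca_cm_c^2=4U_v\mu_v$.

The *energy* of $T$ is
$$\mathcal E(T)=\tfrac\pi2\,a\,m_*^2=2\pi\sum_{v\ne o}U_v\mu_v .$$
The *type* of $T$ consists of the combinatorial tree, the weights, the labels free or bubble, and the signs of the $m_v$.

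When $W\equiv1$, $U(t)$ will be the limit of $u$ at distance $e^{-pt}$ from a concentration centre.

### Results

**Theorem A (quantization).** *Let $u_p\not\equiv0$ solve (1.1) along a sequence $p\to\infty$, with $\mathcal E(u_p)$ bounded. Along a subsequence there are finitely many balanced trees $T_j$ and points $\xi_j\in\Omega$, not necessarily distinct, such that, as measures on $\overline\Omega$,*
$$pW|u_p|^{p+1}\rightharpoonup\sum_j\mathcal E(T_j)\,\delta_{\xi_j},\qquad pW|u_p|^{p-1}u_p\rightharpoonup\sum_j2\pi\, a(T_j)\,m_*(T_j)\,\delta_{\xi_j}.$$
*Also $\|u_p\|_\infty\to\max_j\max_{T_j}|U|$. The weight $a(T_j)$ is $1$, or it is $1+\alpha_i$ and $\xi_j=q_i$.*

*For each $a$, the energies of balanced trees of weight $a$ form a set with finitely many points in each bounded interval. For $a=1$, a balanced tree is determined by its type.*

Thus below any bound there are only finitely many possible limit energies. They lie in a set that depends only on the exponents $\alpha_i$.

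For the converse, put
$$n_v=\tfrac14m_ve^{-2t_v},\qquad \nu_v=\tfrac14m_ve^{-2t_{v^-}}.$$
At a bubble vertex $v$, put $\beta_c=1+2|\nu_c|$ for each child $c$, and $\beta_\infty=2|n_v|-1$. Call a balanced tree of weight $1$ *nonresonant* if:

* **(N1)** At each free vertex, $\sum_{\{c,c'\}\subset S}m_cm_{c'}\ne0$ for every proper subset $S$ of the children with $|S|\ge2$.
* **(N2)** Each bubble vertex has at most two children. If it has one, then $\beta_c\notin\mathbb Z$. If it has two, then
$$\cos^2\pi\beta_{c_1}+\cos^2\pi\beta_{c_2}+\cos^2\pi\beta_\infty+2\cos\pi\beta_{c_1}\cos\pi\beta_{c_2}\cos\pi\beta_\infty<1.\tag{1.2}$$

**Theorem B (realization).** *Let $W\equiv1$, let $\Omega$ be any smooth bounded domain, and let $T$ be nonresonant. Let $Z$ be the set of minimum points of $R$, or an isolated critical point of $R$ with nonzero degree. For every large $p$ there is a solution $u_p$ with $\mathcal E(u_p)\to\mathcal E(T)$, concentrating at one point $\xi_p$ with $\operatorname{dist}(\xi_p,Z)\to0$.*

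*For each bubble vertex $v$ there are $\xi_v=\xi_p+o(1)$, $\delta_v=e^{-p(t_v+o(1))}$ and $M_v\to U_v$, with $p\delta_v^2|M_v|^{p-1}=1$, such that the following holds. Up to rotations, $p\,(u_p(\xi_v+\delta_vy)/M_v-1)$ converges locally uniformly, away from distinct points $z_c$, to a solution of*
$$-\Delta w=e^w-8\pi\sum_c|\nu_c|\,\delta_{z_c}\ \text{ in }\mathbb R^2,\qquad w=-4|n_v|\log|y|+O(1)\ \text{ at }\infty.\tag{1.3}$$

Let $\nu_0\in(2.093,2.094)$ be the root of $\nu(2\log\nu-1)=1$.

**Theorem C.** *In (i)–(iii), let $W\equiv1$.*

1. *Every limit of $\mathcal E(u_p)/8\pi e$ in $(0,5)$ is one of*
$$1,\ 2,\ 3,\ 4,\quad \tfrac{25}4\left(\tfrac23\right)^{18/25}\approx4.668,\quad 9\cdot2^{-8/9}\approx4.860,\quad(1+\nu_0)^2e^{-\nu_0/(1+\nu_0)}\approx4.864 .$$
*The last three values occur in every domain.*
2. *Towers of every height, and clusters of four or five bubbles with one of the opposite sign, exist in every domain. This proves the conjecture of* [BIP].
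3. *In every domain there are bounded-energy solutions that develop a bubble with two singular points. This disproves the conjecture of* [WWWZ].
4. *For positive solutions and arbitrary $\alpha_i>0$, one has $\|u_p\|_\infty\to\sqrt e$, and all the constants $c_j$ in* [CL, Theorem 1.5] *equal $1$.*

We refer to these four parts as (i)–(iv). All positive integers occur in (i) when $\Omega$ is not simply connected [EMP], so the list cannot be shortened. We do not decide whether trees violating (N1) or (N2) are realized, nor which sums of quanta occur in a given domain.

The relations (T2)–(T3) correspond to those in [WWWZ, Theorem 1.8]. Section 3 derives them directly, including weights and several concentration points. The main new steps are the rigidity of these relations (Section 2) and the gluing method (Section 5).

## 2. Balanced trees

### 2.1 Rigidity

Along an edge of slope $m$, put $b=Ue^{-2t}\in[-1,1]$ and $\nu=\frac14me^{-2t}$. Since $b/\nu=4U/m$, the quantity
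$$I(b,\nu)=2\log|\nu|+\frac b\nu-1$$
is constant along the edge. Denote it by $I_v=I(b_v,n_v)=I(b_{v^-},\nu_v)$. Then
$$\nu_v/n_v=e^{2(t_v-t_{v^-})}>1,\qquad \mathcal E(T)=8\pi e\,a\,e^{I_*}.\tag{2.1}$$
The vertex relations become
$$\text{free:}\quad a_vn_v=\sum_c a_c\nu_c,\qquad a_vn_v^2=\sum_c a_c\nu_c^2;\tag{2.2}$$
$$\text{bubble:}\quad b_v=\sigma_v,\qquad a_v(n_v^2-\sigma_vn_v)=\sum_c a_c(\nu_c^2-\sigma_v\nu_c).\tag{2.3}$$
A leaf is a bubble vertex with $n_v=b_v=\pm1$ and $I_v=0$.

**Lemma 2.1.** *Every vertex $v\neq o$ has $|n_v|\ge1$. At a bubble vertex, $\sigma_vn_v\ge1$ and $\sigma_v\nu_c<-1$. The equality $|U|=e^{2t}$ holds only at bubble vertices.*

*Proof.* At a point where $b=\sigma=\pm1$, the bound $|U|\le e^{2t}$ forces $\sigma\nu\ge\frac12$ on the incoming side and $\sigma\nu\le\frac12$ on each outgoing side.

Argue by induction from the leaves, so that $|\nu_c|>1$. At a bubble vertex we get $\sigma_v\nu_c<-1$, and then (2.3) gives $\sigma_vn_v\ge1$. At a free vertex,
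$$|n_v|=\frac{\sum a_c\nu_c^2}{|\sum a_c\nu_c|}>1 .$$
Finally, wherever $|b|=1$ the incoming and outgoing slopes have opposite signs. This is impossible inside an edge or at a free vertex. ∎

**Proposition 2.2.** *Each type admits only finitely many energies, and only finitely many types have energy below a given bound.*

*For $a=1$, each type admits at most one balanced tree, and this tree is infinitesimally rigid in the following sense. Regard $U$ as a function of the numbers $(t_v,m_v)$. Linearize (T3), the equations $\mu_v=0$ at free vertices, and the equations $U_v=\sigma_ve^{2t_v}$ at bubble vertices. The only solution is $\dot t=\dot m=0$.*

*Proof.* By Lemma 2.1, each bubble vertex contributes $2\pi U_v\mu_v\ge8\pi$ to the energy. There are fewer free vertices than leaves. So an energy bound leaves finitely many types.

Fix a type and work from the leaves. Given $I_c$ and the sign of $\nu_c$, the equation $I(b,\nu)=I_c$ has at most one solution $\nu=\nu_c(b)$ with $|\nu|\ge1$. It is defined for $b$ in a compact subinterval of $[-1,1]$, is analytic near that interval, and satisfies
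$$(2\nu_c-b)\nu_c'+\nu_c=0,\qquad\text{hence }\nu_c'<0.\tag{2.4}$$

At a bubble vertex, $b_v=\operatorname{sgn}m_v$ is prescribed. So the $I_c$ determine the $\nu_c$, then $n_v$, then $I_v$.

At a free vertex, put
$$n(b)=a_v^{-1}\sum_c a_c\nu_c(b),\qquad \Psi(b)=a_vn(b)^2-\sum_c a_c\nu_c(b)^2 .$$
Then $\Psi(b_v)=0$. If $\Psi$ has finitely many zeros, $I_v$ has finitely many possible values. Otherwise $\Psi\equiv0$ by analyticity, and (2.4) gives
$$a_vn^2\frac d{db}I(b,n(b))=\sum_ca_c\big((2\nu_c-b)\nu_c'+\nu_c\big)=0 .$$
So $I_v$ has a single possible value. By induction and (2.1), the type has finitely many energies.

Now let $a=1$. At a zero of $\Psi$ we have $|n|>|\nu_c|$ for every $c$. Therefore
$$\Psi'=2\sum_c(n-\nu_c)\nu_c'$$
is nonzero and has the sign of $-n$. Since $n(b)$ is decreasing, the set where it has the prescribed sign is an interval. On this interval $\Psi$ has at most one zero, and that zero is simple. So all $b_v$, $n_v$ and $\nu_c$ are determined. The condition $b_o=0$ determines $\nu_*$, and (2.1) gives the heights.

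The linearized equations follow the same induction. If all $\dot I_c=0$, then $\dot b_v=0$, either by (2.3) or because $\Psi'\neq0$. Hence $\dot\nu_c=\dot n_v=\dot I_v=0$. At the end $\dot\nu_*=0$, and (2.1) gives $\dot t=\dot m=0$. ∎

**Lemma 2.3.** *If $U\ge0$, then every slope equals $4\sqrt e$, and $\max U=\sqrt e$.*

*Proof.* All $\mu_v\ge0$, so all slopes are positive. By Lemma 2.1, every bubble vertex is a leaf. If all children of a free vertex have $I_c=0$, they share the same $\nu_c$, and (2.2) gives $n_v=\nu_c$. By induction all slopes agree and $I_*=0$. Hence $m_*=4\sqrt e$, and $U=m/4=\sqrt e$ at the leaves. ∎

### 2.2 Three families of weight 1

Trees can be built from the leaves by solving (2.2)–(2.3) and ending the last edge where $b=0$. Since $db/dt=4\nu-2b$ and $|\nu|\ge1$, the function $b$ is monotone on each edge. So $|b|\le1$ need only be checked at the vertices.

A positive leaf attached at a vertex with value $b$ has $\nu=x(b)$, where $x(1-2\log x)=b$. A negative leaf has $\nu=-y(b)$, where $y(b)=x(-b)$. The function $x$ decreases from $\nu_0$ to $1$ on $[-1,1]$, and $x(0)=\sqrt e$.

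**Towers.** These are paths of bubble vertices. Number the vertices from the leaf and take absolute values. Then
$$n_1=1,\qquad 2\log(\nu_j/n_j)=1/n_j+1/\nu_j,\qquad n_{j+1}=\nu_j+1 .$$
Put $d_j=\nu_j-n_j$. The trapezoid and midpoint bounds for $\int_{n_j}^{\nu_j}ds/s$ give
$$1<d_j<1+\frac{d_j^2}{4n_j\nu_j}.$$
Hence $d_j<4/3$, $n_j\ge2j-1$ and $\nu_j>2j$. It follows that
$$0<\nu_j-2j=\sum_{i\le j}(d_i-1)<\frac49\sum_{i\ge1}\frac1{(2i-1)2i}<\frac12 .$$
So every tower is nonresonant. The tower of height two has $e^{I_*}=(1+\nu_0)^2e^{-\nu_0/(1+\nu_0)}$.

**Clusters.** Let $*$ be free, with $k$ positive leaves and one negative leaf. Then (2.2) reads $(k-1)x=2y$ and $n_*=(k+1)x/2$. We need $b_*=4t_*n_*>0$. The ratio $y/x$ increases from $1$ to $\nu_0$ on $[0,1]$, so the tree exists exactly for $k=4,5$.

The slopes of the leaves are proportional to $(2,\dots,2,1-k)$. For $j$ positive leaves together with the negative one, the sum in (N1) is proportional to $j(j-k)$. So (N1) holds.

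Put $\pi_c=\nu_c^2/n_*^2$. Summing the equations $\pi_cI(b_*,\nu_c)=0$ gives $I_*=-\sum\pi_c\log\pi_c$. Thus $e^{I_*}=\frac{25}4(\frac23)^{18/25}$ for $k=4$, and $e^{I_*}=9\cdot2^{-8/9}$ for $k=5$. These values agree with [BIP].

**The fork.** Let $*$ be a bubble vertex with two leaves. Then $\beta_{c_1}=\beta_{c_2}=\beta=1+2\nu_0$, and (2.3) gives $\beta_\infty^2=2\beta^2-1$. Condition (1.2) factors as
$$(1+\cos\pi\beta_\infty)(\cos2\pi\beta+\cos\pi\beta_\infty)<0 .$$
From $2.093<\nu_0<2.094$ we get $10.37<2\beta<10.38$ and $7.26<\beta_\infty<7.27$. The first factor is positive, and the second is less than $\cos(0.37\pi)-\cos(0.27\pi)<0$. So the fork is nonresonant.

### 2.3 The bottom of the spectrum

**Proposition 2.4.** *Up to sign, the balanced trees of weight $1$ with $\mathcal E(T)<5\cdot8\pi e$ are the single edge, the tower of height two, and the two clusters.*

*Proof.* Since $b_*/n_*>0$, (2.1) gives $n_*^2<5e<13.6$.

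We have $(x^2)'=-2x/(1+2\log x)\in[-2,-\sqrt e]$. Hence
$$x^2+y^2\ge2e-(2-\sqrt e)>5 .$$
Since $x,y\ge1$, this also gives $xy>2$.

First consider a non-leaf vertex whose children are all leaves. If it is a bubble vertex, then $|n|=1+\nu_0$ with one child, and $|n|>4$ with more.

If it is free, assume by symmetry that $n=kx-ly>0$, where there are $k$ positive and $l$ negative leaves. Then $n^2=kx^2+ly^2$, which forces $l\ge1$ and $k\ge2$.

For $l=1$, the relation $(k-1)x=2y$ gives $k\le5$, and
$$n^2=\frac{(k+1)^2}{4+(k-1)^2}\,(x^2+y^2)>9 .$$

For $l\ge2$, we claim that $n^2>13.6$.

* If $k=2$, then $2x-ly>\sqrt2\,x$. So $y/x<0.3<1/\nu_0$, which is impossible.
* If $k=3$ and $l=2$, then $x/y=1+\sqrt{2/3}$. So $n^2>2.75(x^2+y^2)>13.6$.
* If $k=3$ and $l\ge3$, then $n^2>15$.
* If $k\ge4$, then $n>2x$. So $n^2=xn+lxy+ly^2>2(x^2+y^2)+2xy>14$.

By (2.2)–(2.3), $|n_v|>|\nu_c|$ at every vertex, and $|n_v|\ge|\nu_c|+1$ at a bubble vertex. Hence every non-leaf vertex has $|n_v|>3$.

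Suppose that $*$ has a non-leaf child $c_1$. Then $*$ is free, and its other children satisfy $\sum\nu_c^2<4.6$. They are therefore leaves of one sign, say $j$ leaves with a common value $\nu$. Now (2.2) gives $6<2|\nu_{c_1}|=(j-1)|\nu|<4.6$, a contradiction.

So all children of $*$ are leaves, and the cases above leave only the stated trees. ∎

## 3. Proof of Theorem A

By Proposition 2.2, it remains to construct the trees. We pass to subsequences freely. Put
$$V=pu,\qquad Q=pW|u|^{p-1},\qquad f=Qu=-\Delta V .$$
By Hölder's inequality, $\int Q$ and $\int|f|$ are bounded. Green's formula gives
$$p\|u\|_\infty\le C\log(2+\|f\|_\infty)\le Cp\,(1+\log^+\|u\|_\infty),$$
so $\|u\|_\infty\le C$. The Poincaré inequality gives $\liminf\|u\|_\infty\ge1$.

For $X=x-x_0$, with $x_0$ arbitrary, we have the Pohozaev identity
$$\frac p{p+1}\int_D(2+X\cdot\nabla\log W)fu=\int_{\partial D}\Big[\partial_{\mathbf n}V\,X\cdot\nabla V-\Big(\frac{|\nabla V|^2}2-\frac{p\,fu}{p+1}\Big)X\cdot\mathbf n\Big].\tag{3.1}$$
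Steps 1 and 2 adapt arguments from [Dr, DIP1, DIP2].

**Step 1: centres.** We find finitely many sequences of centres $x_i$, including the zeros of $W$, such that
$$d(x)^2Q(x)\le C,\qquad d(x)=\min\big(1,\min_i|x-x_i|\big).\tag{3.2}$$
Start with the zeros of $W$. Suppose that $\max d^2Q\to\infty$, and let $x_0$ be a maximum point. Put $\varepsilon=Q(x_0)^{-1/2}$, so that $\varepsilon=o(d(x_0))$.

On bounded sets, $\tilde u(y)=u(x_0+\varepsilon y)/u(x_0)$ satisfies $|\tilde u|^{p-1}\le1+o(1)$ and $|\Delta\tilde u|\le2/p$. If $\operatorname{dist}(x_0,\partial\Omega)/\varepsilon$ stayed bounded, the limit would be a harmonic function on a half-plane that vanishes on the boundary and attains its maximum $1$. This is impossible.

Harnack's inequality now bounds $p(\tilde u-1)$ on the unit disc. Since $\liminf|u(x_0)|\ge1$, we get
$$\int_{B(x_0,\varepsilon)}fu\ge c_0>0$$
with a universal constant $c_0$. Add $x_0$ to the list.

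These discs are disjoint. Indeed, $d^2Q$ is bounded on the double of each earlier disc, and $\varepsilon=o(d(x_0))$. So the process stops.

**Step 2: no boundary concentration.** Let $\mathcal C$ be the set of limits of the centres. Green's formula and (3.2) give $|\nabla V|\le C/d$. Thus $V$ is locally bounded, and $f\to0$ locally uniformly, on $\overline\Omega\setminus\mathcal C$. Hence $V$ converges in $C^1_{\rm loc}(\overline\Omega\setminus\mathcal C)$ to a linear combination of the functions $G(\cdot,\xi)$ with $\xi\in\mathcal C\cap\Omega$.

Suppose that $\xi\in\mathcal C\cap\partial\Omega$. Apply (3.1) on $\Omega\cap B(\xi,r)$, for small $r$, with $x_0=\xi+\tau\mathbf n(\xi)$. Choose $|\tau|\le2r$ so that
$$\int_{\partial\Omega\cap B(\xi,r)}(\partial_{\mathbf n}V)^2X\cdot\mathbf n=0 .$$
The limit of $V$ is smooth near $\xi$, so the right side of (3.1) is $O(r^2)+o(1)$. The left side is at least $c_0$. This is a contradiction, so $\mathcal C\subset\Omega$.

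**Step 3: the limit forest.** For $s>0$, let $B_i(s)=B(x_i,e^{-ps})$. Let $U_i^p(s)$ be the mean of $u$ on $\partial B_i(s)$, and put
$$k_i^p=\frac1{2\pi}\int_{B_i(s)}f,\qquad E_i^p=\int_{B_i(s)}fu,\qquad L_i^p=\int_{B_i(s)}|f| .$$
Then $(U^p_i)'=k_i^p$. By Helly's theorem, these three integrals converge pointwise to functions $k_i,E_i,L_i$ of bounded variation. They vanish for large $s$, because $|f|\le C^p$. The functions $U_i^p$ converge uniformly to Lipschitz functions $U_i$. We have $U_i(0+)=0$, since $u=O(1/p)$ on a circle of small fixed radius.

Let $s_{ij}=\lim(-p^{-1}\log|x_i-x_j|)$. Take one ray $(0,\infty)$ for each centre, and glue rays $i$ and $j$ along $(0,s_{ij}]$. Since $s_{il}\ge\min(s_{ij},s_{jl})$, the result is a forest. Add a root at $s=0$ to each component.

For $s<s_{ij}$, small $\kappa>0$ and large $p$, we have $B_i(s+\kappa)\subset B_j(s)\subset B_i(s-\kappa)$. So $U$, and the one-sided limits of $k$ and $E$, are well defined on the forest.

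Each component contains the ray of at most one zero $q_i$ of $W$. Put $a=1+\alpha_i$ on that ray and $a=1$ elsewhere. Define
$$t=\int_0^sa\,ds',\qquad m=k/a=dU/dt .$$

**Step 4: the obstacle and the mass balance.** Let $x$ be near $\mathcal C$, let $x_i$ be a nearest centre, and write $r=|x-x_i|=e^{-ps}$. Then
$$V(x)-pU_i^p(s)=\frac1{2\pi}\int\log\frac{\max(r,|x'-x_i|)}{|x-x'|}\,f(x')\,dx'+O(1)=O(1).\tag{3.3}$$
Indeed, the kernel is bounded outside $B(x,r/2)$, and $|f|\le Cr^{-2}$ inside that disc.

For each zero $q$ of $W$, the distance $|x-q|$ is comparable to $\max(r,|x_i-q|)$. So for bounded $s$ we have $W(x)=e^{-2p(t-s)+o(p)}$, and
$$(d^2Q)^{1/p}(x)=|U|e^{-2t}+o(1).\tag{3.4}$$
With (3.2), this gives $|U|\le e^{2t}$.

Take a point $P$ at level $s$ on ray $i$. Choose one centre $x_j$ for each outgoing direction at $P$, and put
$$D_\kappa=B_i(s-\kappa)\setminus\bigcup_jB_j(s+\kappa).$$
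By (3.3), $u=U(P)+O(\kappa)+o(1)$ on $D_\kappa$. Using the superscripts $-$ and $+$ for incoming and outgoing limits, we obtain
$$E^--\sum_jE_j^+=2\pi U(P)\Big(k^--\sum_jk_j^+\Big).\tag{3.5}$$
In the same way, $dE=2\pi U\,dk$ as measures on each segment without branch points.

If $|U(P)|<e^{2t}$ and $\kappa$ is small, (3.4) shows that $d^2Q$ is exponentially small on $D_\kappa$. Since $\int_{D_\kappa}d^{-2}=O(p)$, we get $\int_{D_\kappa}|f|\to0$. If $U(P)=\pm e^{2t}$, then $f$ has the sign $\pm$ on $D_\kappa$.

**Step 5: the energy identity.** Let $s$ be a continuity point of $L_i$ that is not a branching level. If the corresponding point lies on the ray of a zero $q$, take $x_i=q$. Choose $r\in[e^{-ps},2e^{-ps}]$ with $r\int_{\partial B(x_i,r)}fu\to0$.

The measures $r^2f(x_i+ry)\,dy$ have bounded mass and converge locally to $2\pi k\,\delta_0$. Near the unit circle their densities are bounded and tend to zero in $L^1$. Green's formula therefore gives
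$$r\nabla V(x_i+ry)\to-ky\quad\text{uniformly on }|y|=1 .$$
On $B(x_i,r)$ we have $(x-x_i)\cdot\nabla\log W=2(a-1)+o(1)$. Hence (3.1) yields $2aE=\pi k^2$, that is,
$$E=\tfrac\pi2\,a\,m^2.\tag{3.6}$$

**Step 6: $U$ is piecewise affine.** Consider a segment without branch points. There $a$ is constant and $|m|$ is nonincreasing, by (3.6). Combining (3.6) with $dE=2\pi aU\,dm$ and $d(m^2)=(m^-+m^+)\,dm$ gives
$$(m^-+m^+-4U)\,dm=0 .$$
By Step 4, $dm$ is thus concentrated on the set
$$\mathcal Z=\{|U|=e^{2t},\ m^-+m^+=4U\}.$$

At each point of $\mathcal Z$ we have $|m^-|\ge2e^{2t}$. If $m^-m^+\le0$, then $m$ jumps by at least $4$, which can happen only finitely often. If $m^-m^+>0$, then $|m^+|\le2e^{2t}$, so no later point of the segment lies in $\mathcal Z$. Hence $\mathcal Z$ is finite and $m$ is piecewise constant.

**Step 7: conclusion.** Since $E$ is nonincreasing along rays, the set where $m=0$ is a union of full subtrees. Delete them. Take as vertices the remaining ends, the branch points, and the points where $m$ or $a$ changes.

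Equations (3.5) and (3.6) give (T3). Step 4 gives the condition in (T2) when $\mu_v\ne0$. If $\mu_v=0$ and $v$ had exactly one child, (T3) would force equal slopes and weights, so $v$ would not be a vertex. Each nonempty component is therefore a balanced tree.

For small $\kappa$, (3.3) gives $|u|\le\frac12$ outside $\bigcup_iB_i(\kappa)$. This region carries no mass or energy in the limit, which proves the convergence of the measures. The limit of $\|u\|_\infty$ also follows from (3.3). ∎

## 4. Local models

For the rest of the proof of Theorem B, $W\equiv1$ and $T$ is nonresonant.

### 4.1 Bubble vertices

For a leaf take $\beta=1$. For a vertex with one child take $\beta=\beta_c$ and $z_c=0$. In both cases (1.3) is solved by
$$w=\log\frac{8\beta^2|y|^{2\beta-2}}{(1+|y|^{2\beta})^2}.$$

For two children we use a theorem of Umehara and Yamada [UY]; see also [Er].

> If three positive numbers $\beta_{c_1},\beta_{c_2},\beta_\infty$ satisfy (1.2), there is a conformal metric of curvature $1$ on the Riemann sphere with cone angles $2\pi\beta_{c_1},2\pi\beta_{c_2},2\pi\beta_\infty$ at $0,1,\infty$, and no other singularity.

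Writing this metric as $\frac12e^w|dy|^2$ gives a solution of (1.3). Inequality (1.2) also implies that none of the three numbers is an integer.

**Lemma 4.1.** *Let $\phi$ be a bounded solution of $\Delta\phi+e^w\phi=0$ on $\mathbb C$, and let $\phi_0=(1-|y|^{2\beta})/(1+|y|^{2\beta})$.*

* *For a leaf, $\phi\in\operatorname{span}(\phi_0,\partial_1w,\partial_2w)$.*
* *For one child, $\phi\in\mathbb R\phi_0$.*
* *For two children, $\phi=0$.*

*Proof.* The first case is the description of the first spherical harmonics.

In the other cases all cone angles exceed $2\pi$. So $\phi$ is $C^2$ in a conformal coordinate at each cone point, including $\infty$. The equations for $w$ and $\phi$ show that the quadratic differential $(\phi_{yy}-w_y\phi_y)\,dy^2$ is holomorphic away from the cone points. It has at most simple poles there. A nonzero quadratic differential on the sphere has at least four poles, counted with multiplicity, so this one vanishes.

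Consequently $h=e^{-w}\phi_{\bar y}$ defines a meromorphic vector field $h\,\partial_y$, and
$$\phi=-4(h'+w_yh).$$
At a cone point of angle $2\pi\beta$, suppose that $h\sim Cy^j$ in a local coordinate, with $C\neq0$. Then $\phi\sim-4C(j+\beta-1)y^{j-1}$. Since $\beta\notin\mathbb Z$ and $\phi$ is bounded, $j\ge1$.

So the field is holomorphic and vanishes at every cone point. With three cone points, $h=0$. With two, $h=Cy$, which gives a multiple of $\phi_0$. ∎

### 4.2 Free vertices

Let the children of a free vertex $v$ have slopes $m_1,\dots,m_k$. By (2.2), $\sum_{i<j}m_im_j=0$, so $k\ge3$. On configurations of distinct points with $z_1=0$ and $z_2=1$, put
$$K_v=2\pi\sum_{i<j}m_im_j\log|z_i-z_j| .$$
The next argument follows the idea of O'Neil's count of vortex equilibria [ON].

**Lemma 4.2.** *$K_v$ has an isolated critical point with nonzero degree.*

*Proof.* Put $\varphi_i=\sum_{j\ne i}m_im_j/(z_i-z_j)$. Since $\sum\varphi_i=0$ and $\sum z_i\varphi_i=0$, a configuration is critical exactly when all $\varphi_i$ vanish. This is equivalent to
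$$\sum_{i<j}\frac{m_im_j}{(\zeta-z_i)(\zeta-z_j)}\equiv0 .\tag{4.1}$$
Multiply by $\prod_l(\zeta-z_l)$. The result is a polynomial in $\zeta$ of degree at most $k-3$. Its $k-2$ coefficients are homogeneous polynomials of positive degree in $(z_2,\dots,z_k)$. Their common zero set in $\mathbb{CP}^{k-2}$ is nonempty.

At such a zero no two points $z_i$ coincide. Otherwise the coefficient of a double pole in (4.1) would contradict (N1). In particular the zero set misses the hyperplane $z_2=0$, so it is finite.

Finally, $\nabla K_v$ is the complex conjugate of a holomorphic map. Its isolated zeros therefore have nonzero degree. ∎

## 5. Proof of Theorem B

We take the rescaled source densities and the logarithmic scales as unknowns. In these variables the problem has a regular limit as $p\to\infty$, so no high-order approximate solution is needed. Bars denote the data of $T$. We write $v\preceq v'$ if $v'$ equals $v$ or descends from it.

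### 5.1 The ansatz

**Parameters.** Let $\omega=(z_c)_{c\ne o}$, where $z_*=\xi\in\Omega$. For the children $c_1,\dots,c_k$ of a vertex $v\ne o$, the points $z_{c_j}\in\mathbb C$ are distinct, $z_{c_1}=0$, and $|z_{c_2}|=1$ if $k\ge2$. We restrict $\omega$ to a compact subset of this manifold, to be chosen in §5.5. All estimates are uniform on it.

Let $\bar w_v$ be the profile from §4.1, rotated so that its singular points are the $z_c$.

**Unknowns.** For $0<\eta<\frac12$, let $\mathcal X$ be the space of continuous functions on $\mathbb R^2$ with finite norm $\sup(1+|y|)^{2+\eta}|\rho|$. Put $N\rho=-\frac1{2\pi}\log|\cdot|*\rho$. The unknown $\mathbf x$ consists of:

* a height $t_v\in\mathbb R$ and a density $\rho_v\in\mathcal X$ for each $v\ne o$;
* a density $\rho_o\in C(\overline\Omega)$;
* a multiplier $\lambda_v\in\mathbb R^2$ for each leaf, with $\lambda_v=0$ at other vertices;
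* a constant $\gamma_v\in\mathbb R$ for each bubble vertex with two children.

With $t_o=0$ and $\xi_o=0$, define
$$\delta_v=e^{-pt_v},\qquad \xi_c=\xi_{c^-}+\delta_{c^-}z_c,\qquad \mu_v=\frac1{2\pi}\int\rho_v,$$
$$m_v=\sum_{v'\succeq v}\mu_{v'},\qquad U_v=\sum_{o\prec c\preceq v}m_c(t_c-t_{c^-}).$$
Define the local potentials
$$\Phi_v=N\rho_v-\sum_cm_c\log|y-z_c|\quad(v\neq o),\qquad \Phi_o=\int G(\cdot,x')\rho_o(x')\,dx'+2\pi m_*G(\cdot,\xi).$$

The base point $\mathbf x_0(\omega)$ has $t_v=\bar t_v$ and $\lambda_v=0$. Its densities are $\rho_v=\bar U_ve^{\bar w_v}$ at bubble vertices and $\rho_v=0$ elsewhere. By (1.3), $m_v=\bar m_v$ there, and Liouville's theorem gives
$$\bar w_v=\bar\gamma_v+\Phi_v/\bar U_v$$
for a constant $\bar\gamma_v$. The base point has $\gamma_v=\bar\gamma_v$. At bubble vertices with fewer than two children, we keep $\gamma_v=\bar\gamma_v$ fixed.

We work in the ball $\|\mathbf x-\mathbf x_0(\omega)\|\le\varepsilon_0$. Small constants are chosen in the order $\kappa,\eta,\varepsilon_0$. In particular, all edge lengths in this ball exceed $5\kappa$.

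**Cutoffs.** Let $\psi$ be a radial cutoff with values in $[0,1]$, equal to $1$ on $B_1$ and $0$ outside $B_2$, such that $\sqrt\psi$ and $\sqrt{1-\psi}$ are smooth. Put
$$\psi_o=1,\qquad \psi_c(x)=\psi\big(e^{\kappa p}(x-\xi_c)/\delta_{c^-}\big),\qquad \zeta_v=\Big(\psi_v-\sum_c\psi_c\Big)^{1/2}.$$
Then $\sum_v\zeta_v^2=1$. We view $\zeta_v$ in the coordinate $y=(x-\xi_v)/\delta_v$. It is supported in
$$D_v=\{|y|\le2e^{-\kappa p}\delta_{v^-}/\delta_v,\ \ |y-z_c|\ge e^{-\kappa p}\text{ for all children }c\}.$$
For $v=o$, replace the first condition by $y\in\overline\Omega$.

Fix a small $r_0>0$ and put $\chi_c(y)=\psi((y-z_c)/r_0)$. Let $\Gamma_c$ be the annulus $r_0\le|y-z_c|\le2r_0$.

Define $V\in H_0^1(\Omega)$ by
$$-\Delta V=\sum_v\delta_v^{-2}(\zeta_v\rho_v)\Big(\frac{x-\xi_v}{\delta_v}\Big),$$
and put $V_v(y)=V(\xi_v+\delta_vy)$. Call a quantity *negligible* if it and its first derivative in $\mathbf x$ are uniformly $O(e^{-\epsilon p})$ for some $\epsilon>0$.

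**Lemma 5.1.** *On $D_v$ we have $V_v=A_v+\Phi_v+r_v$, where*
$$A_v=pU_v+\sum_{o\prec c\preceq v}\big(\Phi_{c^-}+m_c\log|\cdot-z_c|\big)(z_c)$$
*and $r_v$ is negligible. On each $\Gamma_c$, $\nabla r_v$ is negligible too. The $\omega$-derivatives of $A_v$, of $V_v$ on $D_v$, and of $\nabla V_v$ on $\Gamma_c$ are $O(pe^{\kappa p})$.*

*Proof.* Put $\hat N\rho=N\rho+\frac1{2\pi}(\int\rho)\log|y|$. We use the elementary bounds
$$|\nabla N\rho|\le\frac{C\|\rho\|}{1+|y|},\qquad |\hat N\rho|+|y||\nabla\hat N\rho|\le C\|\rho\|\,|y|^{-\eta}\quad(|y|\ge1).\tag{5.1}$$

For a vertex $j\neq o$, the set $\{\zeta_j\ne1\}$ lies in exponentially small discs and the exterior of an exponentially large disc. The derivative $D_{\mathbf x}\zeta_j$ is $O(p)$ and is supported in the exterior part. Hence $\int(1-\zeta_j)\rho_j$ is negligible, and so is $N((1-\zeta_j)\rho_j)$ on $|y|\le e^{Cp}$.

Let $x=\xi_v+\delta_vy$ with $y\in D_v$, and put $y_j=(x-\xi_j)/\delta_j$. The source at $j\ne o$ contributes to $V(x)$ the amount
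$$N(\zeta_j\rho_j)(y_j)+\frac{pt_j}{2\pi}\int\zeta_j\rho_j-\int H(x,\xi_j+\delta_jy')\,(\zeta_j\rho_j)(y')\,dy' .$$
Up to negligible terms, the last integral is $2\pi\mu_jH(x,\xi)$, and $x$ may be replaced by $\xi$ if $v\ne o$. Up to negligible terms, the first two terms add up as follows.

| Position of $j$ | Contribution |
|---|---|
| $j=v$ | $pt_v\mu_v+N\rho_v(y)$ |
| $j=c^-$, with $c\preceq v$ | $pt_j\mu_j+N\rho_j(z_c)$ |
| $j\succeq c$, with $c^-=v$ | $\mu_j(pt_v-\log\lvert y-z_c\rvert)$ |
| $j\succeq c'$ and $v\succeq c$, with $c\ne c'$ siblings | $\mu_j(pt_{c^-}-\log\lvert z_c-z_{c'}\rvert)$ |

In the second row we used that $y_j-z_c$ is negligible. In the last two rows, $|y_j|$ is exponentially large and $|D_{\mathbf x}y_j|\le Cp|y_j|$. So (5.1) reduces the contribution to $-\mu_j\log|x-\xi_j|$. Moreover, $x-\xi_j$ equals $\delta_v(y-z_c)$ in the third row and $\delta_{c^-}(z_c-z_{c'})$ in the fourth, up to a negligible relative error.

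The root source is treated as in the first two rows. Summing over all sources gives the expansion, where $pU_v$ arises by summation by parts.

Differentiating in $\omega$ produces two kinds of terms. Derivatives of cutoffs are $O(e^{\kappa p})$. Relative displacements of the sources contribute at most $C(1+\sum_c|y-z_c|^{-1})$, by (5.1). This gives the bounds on $\omega$-derivatives.

Near $\Gamma_c$, the functions $r_v$, $D_{\mathbf x}r_v$ and $\partial_\omega V_v$ are harmonic. Interior estimates give the statements about gradients. ∎

### 5.2 The equations and their limit

At a bubble vertex, put
$$M_v=\sigma_v(p\delta_v^2)^{-1/(p-1)},\qquad w_v=\gamma_v+\frac{V_v-A_v}{M_v},\qquad \tilde V_v=M_v(p+w_v).$$
At free vertices and at the root, put $\tilde V_v=V_v$. Define
$$g_v=\delta_v^2\,|\tilde V_v/p|^{p-1}\tilde V_v,\qquad P_v=\frac{g_v\tilde V_v}{p+1}.$$
Thus $g_v=M_v|1+w_v/p|^{p-1}(1+w_v/p)$ at a bubble vertex. Define the stress tensor, and the force on a child $c$ of $v$, by
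$$S_v=-\nabla V_v\otimes\nabla V_v+\big(\tfrac12|\nabla V_v|^2-P_v\big)\mathrm{Id},\qquad F_c=-\int S_v\nabla\chi_c\,dy .$$

Let $Y(y)=\psi(y)y$. We solve the system $\mathcal F_p(\mathbf x,\omega)=0$ given by
$$\begin{aligned}
&\text{(E1)}&&\rho_v-\zeta_vg_v-\lambda_v\cdot Y=0&&\text{at every vertex},\\
&\text{(E2)}&&A_v/p-M_v(1+\gamma_v/p)=0&&\text{at bubble vertices},\\
&\text{(E3)}&&\textstyle\sum_cz_c\cdot F_c=0&&\text{at vertices with at least two children},\\
&\text{(E4)}&&\textstyle\int\rho_vY=0&&\text{at leaves}.
\end{aligned}$$
For fixed large $p$, the map $\mathcal F_p$ is $C^1$ in $(\mathbf x,\omega)$, because potentials of bounded densities are locally $C^{1,1/2}$.

Equation (E2) says that $\tilde V_v=V_v$. So at a zero of $\mathcal F_p$, the function $u=V/p$ satisfies
$$-\Delta V-p|u|^{p-1}u=\sum_{\text{leaves }\ell}\mathcal R_\ell,\qquad \mathcal R_\ell=\delta_\ell^{-2}\,\lambda_\ell\cdot Y\Big(\frac{x-\xi_\ell}{\delta_\ell}\Big).\tag{5.2}$$

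Define the limit map $\mathcal F_\infty$ by the following substitutions.

* Replace $\zeta_v$ by $1$, and $\nabla V_v$ by $\nabla\Phi_v$.
* At bubble vertices, take $M_v=\sigma_ve^{2t_v}$, $w_v=\gamma_v+\Phi_v/M_v$, $g_v=M_ve^{w_v}$ and $P_v=M_vg_v$.
* At other vertices, take $g_v=P_v=0$.
* Replace (E2) by $U_v-M_v=0$.

The map $\mathcal F_\infty$ has bounded second derivatives in $\mathbf x$.

**Lemma 5.2.** *For suitable $\kappa,\eta,\varepsilon_0$, we have $\mathcal F_p\to\mathcal F_\infty$ in $C^1$ with respect to $\mathbf x$, uniformly in $\omega$. Also $\|\partial_\omega\mathcal F_p\|=O(e^{2\kappa p})$.*

*Proof.* Lemma 5.1 handles every term except the nonlinearities. It also gives, on $D_v$,
$$\frac{\tilde V_v}p=\bar U_v-\bar m_v\frac{\log^+|y|}p+\sum_c\bar m_c\frac{\log^+(1/|y-z_c|)}p+O(\varepsilon_0)+o(1),\tag{5.3}$$
where the second term is absent for $v=o$. Moreover, $D_{\mathbf x}\tilde V_v=O(p)$. We consider three regions.

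*The region $|y|\le e^{\kappa p}$, when $v$ is free or is the root.* Here $|\bar U_v|<e^{2\bar t_v}$ by Lemma 2.1. For small $\kappa$ and $\varepsilon_0$, (5.3) shows that $(1+|y|)^3\delta_v^2|\tilde V_v/p|^{p-1}$ is exponentially small. So $g_v$ and $P_v$ are negligible in the weighted norm.

*The region $|y|\le e^{\kappa p}$, when $v$ is a bubble vertex.* For small $\kappa$ we have $|w_v|\le p/2$. The exponents $4|n_v|$ and $4|\nu_c|$ of $\bar w_v$ are at least $4$. Hence, for small $\varepsilon_0$,
$$(1+w_v/p)^{p-1}\le e^{(1-1/p)w_v}\le C(1+|y|)^{-3}\prod_c\min(1,|y-z_c|)^3 .$$
The derivative $D_{\mathbf x}w_v$ grows at most logarithmically at the $z_c$ and at infinity. So the weighted norms of $g_v$ and $D_{\mathbf x}g_v$ are uniformly small near these points, as are those of their limits. On compact sets away from the $z_c$, the functions $g_v$, $P_v$ and their $\mathbf x$-derivatives converge uniformly.

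*The region $|y|=e^{p\tau}\ge e^{\kappa p}$.* By (5.3),
$$\big(|y|^2\delta_v^2|\tilde V_v/p|^{p-1}\big)^{1/p}=|\bar U|e^{-2t}+O(\varepsilon_0)+o(1).$$
The right side is evaluated at height $t=\bar t_v-\tau$ on the edge ending at $v$. This point is at distance at least $\kappa/2$ from both ends of the edge. By Lemma 2.1, $|\bar U|e^{-2t}\le e^{-3\epsilon}$ there, for some $\epsilon=\epsilon(\kappa)>0$.

Choose $\eta$ so small that $|y|^\eta\le e^{\epsilon p}$ on $D_v$, and then choose $\varepsilon_0$ small. Then $\zeta_vg_v$ is negligible in the weighted norm on this region.

This proves the convergence. The same bounds, together with the last part of Lemma 5.1, give $\|\partial_\omega\mathcal F_p\|\le p^Ce^{\kappa p}$. ∎

### 5.3 Solving the system

**Lemma 5.3.** *We have $\mathcal F_\infty(\mathbf x_0(\omega),\omega)=0$, and $D_{\mathbf x}\mathcal F_\infty$ is invertible there.*

*Proof.* Work in the limit system, at any $\mathbf x$ in the ball, and fix $v\ne o$. Away from the $z_c$,
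$$\operatorname{div}S_v=(\rho_v-g_v)\nabla\Phi_v,\qquad \operatorname{tr}S_v=-2P_v .$$
Let $X=y-\sum_cz_c\chi_c$, and integrate $\operatorname{div}(S_vX)$ over the punctured plane. The boundary terms at infinity and at the $z_c$ give
$$-\pi m_v^2+\pi\sum_cm_c^2=\int(\rho_v-g_v)\,X\cdot\nabla\Phi_v-2\int P_v+\sum_cz_c\cdot F_c.\tag{5.4}$$
At $\mathbf x_0$, equations (E1), (E2) and (E4) hold by construction, and $\int P_v=2\pi\bar U_v\bar\mu_v$. So (5.4) and (T3) give (E3).

The function $X\cdot\nabla\Phi_v$ is bounded. The sum $\sum z_c\cdot F_c$ is either identically zero or a component of $\mathcal F_\infty$. Hence (5.4) also gives
$$\Big|m_v^2-\sum_cm_c^2-4U_v\mu_v\Big|\le C\big(\|\mathcal F_\infty(\mathbf x,\omega)\|+|\lambda_v|\big).\tag{5.5}$$

The map $\rho\mapsto e^{\bar w_v}N\rho$ is compact on $\mathcal X$. There are as many scalar unknowns as scalar equations. So $D_{\mathbf x}\mathcal F_\infty$ is Fredholm of index zero, and it suffices to prove injectivity.

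Let $\dot{\mathbf x}$ lie in the kernel. At a leaf,
$$-\Delta\dot w_v=e^{\bar w_v}\dot w_v+\dot\lambda_v\cdot Y/\bar U_v,$$
with $\dot w_v=O(\log|y|)$ and $\nabla\dot w_v=O(1/|y|)$ at infinity. Testing with $\partial_j\bar w_v$ gives $\dot\lambda_v=0$, because $\int Y_i\,\partial_j\bar w_v$ is a nonzero multiple of the identity matrix.

At free vertices and at the root, (E1) gives $\dot\rho_v=0$. Together with (E2) and (5.5), this shows that $(\dot t,\dot m)$ solves the linearized tree equations. By Proposition 2.2, $\dot t=\dot m=0$.

At a bubble vertex we now have $\int\dot\rho_v=0$. So $\phi=\dot\gamma_v+N\dot\rho_v/\bar U_v$ is bounded and tends to $\dot\gamma_v$ at infinity. Moreover $\dot\rho_v=\bar U_ve^{\bar w_v}\phi$, so Lemma 4.1 applies to $\phi$.

With two children, it gives $\phi=0$. With fewer, $\dot\gamma_v=0$ removes the component along $\phi_0$, and at a leaf (E4) removes the two translation modes. Hence $\dot{\mathbf x}=0$. ∎

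By compactness, the inverse is bounded uniformly in $\omega$. Lemmas 5.2 and 5.3 and the contraction principle give, for large $p$, a locally unique zero $\mathbf x_p(\omega)$ of $\mathcal F_p$. It is $C^1$ in $\omega$ and satisfies
$$\mathbf x_p\to\mathbf x_0\ \text{ uniformly},\qquad\|\partial_\omega\mathbf x_p\|=O(e^{2\kappa p}).\tag{5.6}$$

### 5.4 Removing the multipliers

Evaluate all quantities at $\mathbf x_p(\omega)$, and put
$$J_p(\omega)=\int_\Omega\Big(\frac{|\nabla V|^2}2-\frac{p^2|u|^{p+1}}{p+1}\Big).$$
This is a $C^1$ function of $\omega$. Let $\Theta=\sum_{c\ne o}F_c\cdot dz_c$, a one-form on the parameter manifold.

**Lemma 5.4.** *For large $p$, every critical point of $J_p$ gives a solution of (1.1). Moreover, $dJ_p\to dJ_\infty$ uniformly, where*
$$J_\infty=2\pi^2\bar m_*^2\,R(\xi)+\sum_{v\text{ free}}K_v .$$

*Proof.* For a leaf $\ell$, put $f_\ell=\int\mathcal R_\ell\nabla V$. Since $\nabla V_\ell\to\bar U_\ell\nabla\bar w_\ell$ on the support of $Y$, we have $|\lambda_\ell|\le C\delta_\ell|f_\ell|$. Integration by parts and (5.2) give
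$$F_c=\delta_{c^-}\sum_{\ell\succeq c}f_\ell .\tag{5.7}$$

We claim that $|F_c|\le C|\Theta|$ for every $c$. This is clear for $c=*$. Suppose it holds for $v$, and let $c_1,\dots,c_k$ be the children of $v$.

* The forces $F_{c_j}$ with $j\ge3$ are components of $\Theta$. So is the component of $F_{c_2}$ tangent to the unit circle.
* The radial component of $F_{c_2}$ is then controlled by (E3).
* By (5.7), $\sum_jF_{c_j}=(\delta_v/\delta_{v^-})F_v$. This controls $F_{c_1}$.

The claim follows by induction. Consequently
$$|\lambda_\ell|\le C(\delta_\ell/\delta_{\ell^-})|F_\ell|\le Ce^{-5\kappa p}|\Theta|.\tag{5.8}$$

On the support of $\mathcal R_\ell$, differentiate $V(x)=V_\ell((x-\xi_\ell)/\delta_\ell)$ in $\omega$. Lemma 5.1 and (5.6) give $dV=-\nabla V\cdot d\xi_\ell+O(e^{3\kappa p})$. Therefore
$$dJ_p=\sum_\ell\int\mathcal R_\ell\,dV=-\sum_\ell f_\ell\cdot d\xi_\ell+O\Big(e^{3\kappa p}\sum_\ell|\lambda_\ell|\Big).$$
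Since $\xi_\ell=\sum_{o\prec c\preceq\ell}\delta_{c^-}z_c$, equations (5.7) and (E3) give
$$\sum_\ell f_\ell\cdot d\xi_\ell=\sum_{c\neq o}F_c\cdot(dz_c+z_c\,d\log\delta_{c^-})=\Theta .$$
With (5.8), we obtain $dJ_p=-\Theta+o(|\Theta|)$. So $dJ_p=0$ implies $\Theta=0$, and then all $\lambda_\ell$ vanish. By (5.2), $u$ solves (1.1).

It remains to compute the limit of $\Theta$, which is its value in the limit system at $\mathbf x_0$. If $v$ is free or is the root, evaluating the flux of $S_v$ on small circles gives
$$F_c=2\pi\bar m_c\,\nabla\big(\Phi_v+\bar m_c\log|\cdot-z_c|\big)(z_c).$$
This equals $-\nabla_{z_c}K_v$ when $v$ is free, and $-2\pi^2\bar m_*^2\nabla R(\xi)$ when $v$ is the root.

At a bubble vertex with two children, repeat the derivation of (5.4) with $iX$ in place of $X$. The boundary terms vanish, and $S_v$ is symmetric. We get $iz_{c_2}\cdot F_{c_2}=0$, so this vertex contributes nothing to the limit of $\Theta$. ∎

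### 5.5 A critical point

At each branching vertex, use $z_{c_2}\in S^1$ and the ratios $z_{c_j}/z_{c_2}$ as coordinates. The function $J_\infty$ does not depend on the circle variables, which form a torus $\mathbb T$. Put
$$\mathcal N=\mathcal N_0\times\mathbb T\times\prod_{v\text{ free}}\mathcal N_v .$$
Here $\mathcal N_v$ is a small closed ball around the critical point given by Lemma 4.2. If $Z$ is an isolated critical point, $\mathcal N_0$ is a small closed disc around it. Otherwise $\mathcal N_0=\{R\le r\}$, for a regular value $r$ slightly above $\min R$. This set is compact because $R\to+\infty$ at $\partial\Omega$. We carry out §§5.1–5.4 on a compact neighbourhood of $\mathcal N$.

We use three standard properties of the Conley index [Co, Mc].

* The index of a product is the smash product of the indices.
* The index is invariant under continuation.
* The Euler characteristic of the index of an isolated critical point equals its degree, up to sign.

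The set $\mathcal N$ is an isolating neighbourhood for the flow of $-\nabla J_\infty$ in a product metric. Each factor has an index with nonzero rational homology. For the torus and the sublevel set, this is their ordinary homology. For the other factors it follows from the nonzero degree. By the Künneth formula, the index of $\mathcal N$ is nontrivial.

Suppose that $J_p$ has no critical point in $\mathcal N$. Then $J_p$ decreases strictly along a smooth vector field sufficiently close to $-\nabla J_p$. For this field $\mathcal N$ contains no complete orbit, so its index is trivial. For large $p$ the field is uniformly close to $-\nabla J_\infty$, and $\mathcal N$ is isolating along the linear homotopy between the two fields. This contradicts continuation.

So $J_p$ has a critical point in $\mathcal N$, and Lemma 5.4 gives a solution $u_p$. Shrinking $\mathcal N_0$ by a diagonal argument gives $\operatorname{dist}(\xi_p,Z)\to0$.

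The convergence of the profiles follows from (E2), Lemma 5.1 and (5.6). The functions $V_v/p$ are bounded on $D_v$ and tend to $\bar U_v$ locally uniformly away from the $z_c$. Hence
$$\mathcal E(u_p)=\sum_v\int\zeta_v\rho_v\,\frac{V_v}p\ \longrightarrow\ 2\pi\sum_{v\neq o}\bar U_v\bar\mu_v=\mathcal E(T).$$
Since $\rho_o\to0$, all the energy concentrates at $\xi_p$. This proves Theorem B. ∎

## 6. Proof of Theorem C

By Theorem A, every limit energy is a finite sum of energies of balanced trees. Proposition 2.4 and the values computed in §2.2 give the list in (i).

Towers and the two clusters are nonresonant by §2.2. Theorem B therefore gives (ii) and the last assertion of (i).

Theorem B applied to the fork gives (iii). The profile at its vertex $*$ solves
$$-\Delta w=e^w-8\pi\nu_0(\delta_0+\delta_1),\qquad\int_{\mathbb R^2}e^w<\infty .$$

For (iv), the trees of a positive sequence have $U\ge0$. By Lemma 2.3, $\|u_p\|_\infty\to\sqrt e$. The same lemma shows that, on each tree, the ratio of energy to mass is
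$$\frac{\mathcal E(T)}{2\pi am_*}=\frac{m_*}4=\sqrt e .$$
In [CL, Theorem 1.5], this ratio at a zero of $W$ is $c_j\sqrt e$. Hence $c_j=1$. ∎
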